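\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\lss}{\lesssim_*}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\allowdisplaybreaks

\begin{document}

\title[Smooth planar Euler flows of finite energy]{Regularity, blow-up and non-uniqueness\\ for smooth planar Euler flows of finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

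\begin{abstract}
We study the unforced incompressible Euler equations on $\R^2$ with a $C^\infty$ initial velocity of finite energy, without assuming that the vorticity is bounded at infinity.

If the initial vorticity is in $L^p$ for some $p\ge2$, there is a global classical solution. The exponent $2$ is sharp: we construct a smooth datum, with vorticity in $L^p$ for all $1\le p<2$, whose classical solution is unique and has a velocity that blows up at the origin in finite time. The endpoint $p=2$ rests on a new estimate: finite enstrophy does not bound the velocity, but it bounds the mean velocity of every particle.

We also prove that classical solutions of finite energy are not unique. There is a smooth, rapidly decaying steady velocity field, with vorticity in $L^p$ for every finite $p$, from which a continuum of global, bounded, energy-conserving classical solutions departs.
\end{abstract}

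\maketitle

\section{Introduction}

\subsection{Euler equations}
The velocity $u$ and the pressure $P$ of an ideal fluid filling the plane satisfy
\begin{equation}\label{eq:E}
\partial_tu+(u\cdot\nabla)u+\nabla P=0,\qquad \dive u=0,\qquad u|_{t=0}=u_0.
\end{equation}
The vorticity $\omega=\curl u$ is transported by $u$, and determines it through the Biot--Savart law $u=K*\omega$, where $K(x)=x^\perp/(2\pi|x|^2)$.

We call a solution \emph{regular} if it has finite energy and smooth, compactly supported vorticity. Regular solutions are global and unique~\cite{W33,MB02}. This is usually summarized by saying that smooth planar flows neither blow up nor branch. The proofs, however, use a global bound on the vorticity. We ask what remains true if only smoothness and integrability are assumed.

\begin{definition}[Classical solution]
Let $J$ be a time interval starting at $0$. A \emph{classical solution} on $J$ is a pointwise solution of~\eqref{eq:E} such that $u\in L^\infty_{\rm loc}(J;L^2(\R^2))$ and $\nabla^ku$, $\nabla^k\partial_tu$ are continuous on $J\times\R^2$ for all $k\ge0$.
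\end{definition}

This is the Euler analogue of the almost smooth finite energy solutions that Tao~\cite{T13} studied for the Navier--Stokes equations. Finite energy excludes the spurious solutions driven by a pressure gradient at infinity.

\subsection{Unbounded vorticity}
For a non-decreasing function $\Theta$, the Yudovich space $Y^\Theta$ consists of the functions with $\|\omega\|_{L^p}\les\Theta(p)$ for $1\le p<\infty$. Yudovich~\cite{Y63,Y95} proved uniqueness in $Y^\Theta$ when $\int^\infty dp/(p\,\Theta(p))=\infty$. Crippa and Stefani~\cite{CS24} gave an elementary Lagrangian proof in the uniformly localized spaces $L^1\cap Y^\Theta_{\rm ul}$, under a concavity assumption. They also constructed global weak solutions in $L^1\cap L^p_{\rm ul}$ for $p>2$. Their construction rests on a bound for the displacement of the particles, available because the velocity is bounded when $p>2$. That paper is our starting point.

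Beyond Yudovich's class, weak solutions are not unique. This was shown with a force by Vishik~\cite{V18}, see also~\cite{CFMS}, and recently without a force by Choi~\cite{Ch26}, Coiculescu~\cite{Co26} and Hou, Qin, Song and Zhang~\cite{HQSZ1,HQSZ2}. For admissible solutions with no bound on the vorticity at positive times, see~\cite{A26}. These results concern weak solutions with non-smooth data. Likewise, the singularities in~\cite{EMS} develop from data that are already singular.

Smooth data with small scales placed farther and farther away have been used to make \emph{global} norms grow very fast or become infinite, see~\cite{CZ26,X1,X2}. To our knowledge, neither a local singularity nor a failure of uniqueness had been obtained for classical solutions of finite energy in the plane.

\subsection{Main results}

\begin{theorem}[Regularity]\label{th:reg}
Let $u_0\in C^\infty\cap L^2(\R^2)$ be divergence-free, with $\curl u_0\in L^p(\R^2)$ for some $p\in[2,\infty]$. Then~\eqref{eq:E} has a classical solution on $[0,\infty)$.
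\end{theorem}

For $p>2$ this is easy, because the velocity is bounded and distant vorticity stays distant. For $p=2$ there is no bound on the velocity, and we replace it with the following estimate.

\begin{theorem}[Finite speed of propagation]\label{th:speed}
There is an absolute constant $C$ such that every particle trajectory $X$ of every regular solution satisfies
\[
|X(t)-X(s)|\le C\big(1+|t-s|\,\|u_0\|_{H^1(\R^2)}\big)\qquad\text{for all }s,t.
\]
\end{theorem}

No such bound holds for general divergence-free fields in $L^\infty_tH^1_x$, since a point of very high speed can be made to travel with a particle. Below the exponent $2$, regularity fails.

\begin{theorem}[Blow-up]\label{th:blow}
There is a divergence-free $u_0\in C^\infty\cap L^2(\R^2)$, with $\curl u_0\in L^p(\R^2)$ for every $p\in[1,2)$, such that~\eqref{eq:E} has a classical solution $u$ on $[0,1)$ with
\[
\limsup_{t\uparrow1}\|u(t)\|_{L^\infty(B_r)}=\infty\qquad\text{for every }r>0.
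\]
Every classical solution with datum $u_0$ coincides with $u$ where both are defined. In particular, there is no classical solution on $[0,1]$.
\end{theorem}

Here $B_r$ is the disc of radius $r$ centered at the origin. Uniqueness fails much earlier than regularity, even when all the finite $L^p$ norms of the vorticity are finite.

\begin{theorem}[Non-uniqueness]\label{th:non}
There is a steady solution $u_0\in C^\infty(\R^2)$ of the Euler equations with
\[
|u_0(x)|\les e^{-|x|^2},\qquad \|\curl u_0\|_{L^p}\les p^{3/2}\quad\text{for }1\le p<\infty,
\]
which is the initial datum of a continuum of classical solutions on $[0,\infty)$. All of them are bounded, conserve energy, and transport the vorticity by a flow of $C^\infty$ area-preserving diffeomorphisms.
\end{theorem}

Thus the existence class of~\cite{CS24} is not a uniqueness class, even if datum and solutions are required to be smooth in space.

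\begin{remark}
The vorticities in Theorems~\ref{th:blow} and~\ref{th:non} are necessarily unbounded at infinity. Our solutions are $C^\infty$ in space and $C^1$ in time, and we claim no further time regularity. We do not determine the slowest growth $\Theta$ for which Theorem~\ref{th:non} holds.
\end{remark}

\subsection{Strategy of the proof}
Theorem~\ref{th:speed} follows from an alternative at each scale. If some of the fluid around a particle accompanies it for a while, then the particle moves like a set of controlled area, whose mean velocity can be estimated. If not, the particle keeps meeting new fluid, and the enstrophy is too small to push it all along the way.

For Theorem~\ref{th:blow} we send smaller and faster dipoles towards the origin from farther and farther away. No stability theorem for dipoles is needed. We adapt two known facts on positive vorticity in a half-plane: its center of mass advances at a definite speed, and it hardly moves backwards~\cite{I99,ILL03}.

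For Theorem~\ref{th:non} we use a chain of unstable vortices, each of which triggers a larger one. We take the two-layer vortex from~\cite{HQSZ1}; it is a member of the family studied in~\cite{CFMS}. The use of nearly equal amplitudes and of alternating signs also comes from~\cite{HQSZ1}. There the vortices are patches, are followed in analytic norms, and accumulate at a point. We need two further ingredients. The first is an estimate based on angular impulse, which is uniform under smoothing of the profile. The second is a geometry that lets the chain escape to infinity. Vortices at mutual distances of order one would all be excited at once. We therefore group them in clusters, which slow down the signal between two long jumps.

\subsection{Organization of the paper}
Theorems~\ref{th:reg} and~\ref{th:speed} are proved in Section~\ref{sec:speed}, and Theorem~\ref{th:blow} in Section~\ref{sec:blow}. Section~\ref{sec:cell} treats a single unstable vortex, and Section~\ref{sec:non} contains the proof of Theorem~\ref{th:non}. Two standard facts on classical solutions are proved in Appendix~\ref{app}. We write $a\les b$ for $a\le Cb$.

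\section{Finite speed of propagation (Theorems~\ref{th:reg} and~\ref{th:speed})}\label{sec:speed}

\begin{proof}[Proof of Theorem~\ref{th:speed}]
Rescaling time, we assume that $\|u_0\|_{H^1}=1$. Then $\|u(t)\|_{L^2}\le1$ and $\|\omega(t)\|_{L^2}\le1$ for all $t$. It is enough to bound the displacement over intervals of length at most $1$.

Fix a radial $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. For $k\in\Z$, let
\[
v_k=(\chi(2^k\cdot)K)*\omega,\qquad w_k=v_k-v_{k+1}.
\]
Direct estimates of the kernels give
\begin{equation}\label{eq:basic}
\|\nabla(u-v_k)\|_{L^\infty}\les2^k,\qquad \|v_k\|_{L^2}\les2^{-k},\qquad |w_k(t,x)|\les2^k\int_{x+B_{2^{-k}}}|\omega(t)|.
\end{equation}
Define
\[
\alpha_k=2^k\sup_{|F|\le4^{-k}}\int_F|\omega_0|,\qquad \beta_k=\sup_{L\ge0}\frac1{2L+1}\sum_{|l-k|\le L}\alpha_l,\qquad \theta_k=\beta_k^3.
\]
Then $0<\alpha_k\le\beta_k\le1$, and $|w_k|\les\alpha_k$ at all times. Hardy's inequality for the decreasing rearrangement of $|\omega_0|$ gives $\sum_k\alpha_k^2\les1$. By the maximal theorem on $\Z$,
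\begin{equation}\label{eq:l2}
\sum_k\beta_k^2\les1.
\end{equation}

For a compact time interval $I$, let $j(I)$ be the least integer with $2^{-j(I)}\le|I|$. Set
\[
S=\sup_{X,I}\frac1{|I|}\Big|\int_Iv_{j(I)}(t,X(t))\,dt\Big|,
\]
where $X$ ranges over all trajectories. Since $\omega_0\in L^1\cap L^\infty$, $S$ is finite. We will show that $S\les1$.

\smallskip
\textit{Step 1: nearby trajectories}. If $I'\subset I$, then
\begin{equation}\label{eq:sub}
\Big|\int_{I'}v_{j(I)}(t,X)\,dt\Big|\le\big(S+C(j(I')-j(I))\big)|I'|\les(S+1)|I|.
\end{equation}
The field $u-v_{j(I)}$ has Lipschitz constant $\les1/|I|$. By Gr\"onwall's inequality, two trajectories at distance at most $|I|$ at the beginning of $I$ satisfy
\begin{equation}\label{eq:near}
|X(t)-Y(t)|\les(S+1)|I|\qquad\text{for }t\in I.
\end{equation}

\smallskip
\textit{Step 2: bonds}. Fix a trajectory $X$. Let $E_k(t)$ be the set of initial positions of the particles that are within distance $2^{-k}$ of $X(t)$ at time $t$. We call $I=[t,t']$ a \emph{bond of level $k$} if
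\[
2^{-k}\le t'-t\le2^{-k}/\theta_k\qquad\text{and}\qquad |E_k(t)\cap E_k(t')|\ge\theta_k4^{-k}.
\]
We claim that every bond satisfies
\begin{equation}\label{eq:bond}
\Big|\int_Iv_{j(I)}(t,X)\,dt\Big|\le(C+S/2)|I|.
\end{equation}
Let $E=E_k(t)\cap E_k(t')$. Put $j=j(I)-j_0$, with $j_0\ge1$ to be chosen, and $k'=k+\lceil\log_2(1/\theta_k)\rceil$. Then
\begin{equation}\label{eq:mid}
\sum_{j\le l<k'}\alpha_l\les\big(j_0+\log(1/\theta_k)\big)\beta_k\les j_0.
\end{equation}
If $Y$ starts in $E$, the displacements of $X$ and $Y$ over $I$ differ by at most $2|I|$. Hence~\eqref{eq:basic} and~\eqref{eq:near} give
\[
\Big|\int_Iv_j(t,X)\,dt-\int_Iv_j(t,Y)\,dt\Big|\les\big(1+2^{-j_0}(S+1)\big)|I|.
\]
By~\eqref{eq:mid}, $|v_j|\le Cj_0+|v_{k'}|$. The flow preserves area, so the average of $|v_{k'}(t,Y)|$ over $E$ is at most $|E|^{-1/2}\|v_{k'}\|_{L^2}\les1$. Averaging over $E$ and using $|v_j-v_{j(I)}|\les j_0$, we obtain~\eqref{eq:bond} when $j_0$ is a large absolute constant.

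\smallskip
\textit{Step 3: selection of bonds}. Fix an interval $I_0$. Let $k_0=j(I_0)$ and choose $k_1>k_0$ with $\|v_{k_1}\|_{L^\infty}\le1$ at all times. The bonds contained in $I_0$ with levels in $[k_0,k_1)$ form a compact family. Select a longest one, then a longest one whose interior is disjoint from those already selected, and so on. The process stops after finitely many steps.

Let $T_k$ be $I_0$ minus the selected bonds of length at least $2^{-k}$. Along $X$ we have
\begin{equation}\label{eq:dec}
\int_{I_0}v_{k_0}=\sum_{k_0\le k<k_1}\int_{T_k}w_k+\sum_{I\text{ selected}}\int_I(v_{j(I)}-v_{k_1})+\int_{I_0}v_{k_1}.
\end{equation}
Every bond of the family overlaps a selected bond that is at least as long, and the latter contains one of its endpoints. Therefore \emph{no bond of level $k$ has both endpoints in $T_k$}.

\smallskip
\textit{Step 4: times without bonds}. Fix $k\in[k_0,k_1)$ and put $\tau=2^{-k}/\theta_k$. If $\tau>|I_0|$, then $\alpha_k\le\theta_k^{1/3}\le2^{(k_0-k)/3}$. All such levels together contribute $O(|I_0|)$ to~\eqref{eq:dec}.

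If $\tau\le|I_0|$, divide $I_0$ into at most $2|I_0|/\tau$ intervals $J$ of length at most $\tau$. For each of them let
\[
g=\frac1\tau\int_{J\cap T_k}\mathbf 1_{E_k(t)}\,dt.
\]
Then $0\le g\le1$ and $\int g\les4^{-k}$. Moreover
\[
\int g^2=\frac1{\tau^2}\iint_{(J\cap T_k)^2}|E_k(t)\cap E_k(t')|\,dt\,dt'\les\theta_k4^{-k}.
\]
Indeed, the pairs with $|t-t'|<2^{-k}$ have measure at most $2\theta_k\tau^2$, and the other pairs are not bonds. Consequently $|\{g>s\}|\les4^{-k}\min(1/s,\theta_k/s^2)$.

Since $\alpha_l\le(2|l-k|+1)\beta_k$, a set $F$ with $|F|\les\mu4^{-k}$ satisfies
\[
\int_F|\omega_0|\les2^{-k}\beta_k\sqrt\mu\,(1+|\log\mu|).
\]
We apply this to $F=\{g>s\}$ and integrate over $s\in(0,1)$. Using the transport of vorticity, we find
\[
\int_{J\cap T_k}|w_k(t,X)|\,dt\les2^k\tau\int|\omega_0|\,g\les\tau\beta_k\sqrt{\theta_k}\,(1+|\log\theta_k|)^2\les\tau\beta_k^2.
\]
By~\eqref{eq:l2}, these levels also contribute $O(|I_0|)$.

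\smallskip
\textit{Step 5: conclusion}. From~\eqref{eq:bond}, \eqref{eq:dec} and Step~4 we get $S\le C+S/2$, so $S\les1$. By~\eqref{eq:sub}, the integral of $v_0$ along a trajectory over an interval of length at most $1$ is bounded. Finally, $u-v_0$ is bounded in $L^2$ and Lipschitz, hence bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:reg}]
Write $u_0=\nabla^\perp\psi$ and let $\psi_n$ be the mean of $\psi$ on $B_n$. Let $u^n$ be the regular solution with datum $\nabla^\perp(\chi(\cdot/n)(\psi-\psi_n))$. Since $u_0\in L^2\cap L^p$, Poincar\'e's inequality bounds the energies and the $L^p$ norms of the vorticities, uniformly in $n$. If $p>2$, the velocities are therefore uniformly bounded. If $p=2$, Theorem~\ref{th:speed} applies. In both cases we conclude by Lemma~\ref{lem:comp}.
\end{proof}

\section{Blow-up (Theorem~\ref{th:blow})}\label{sec:blow}

In this section all vorticities are odd in $x_2$, and we call the corresponding solutions \emph{odd}. Write $\bar y=(y_1,-y_2)$. For a function $\zeta\ge0$ on the upper half-plane, define
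\[
M=\int\zeta,\quad \Pi=\int x_2\zeta,\quad E=\iint G(x,y)\zeta(x)\zeta(y),\quad F=\iint H(x,y)\zeta(x)\zeta(y),
\]
where
\[
G(x,y)=\frac1{2\pi}\log\frac{|x-\bar y|}{|x-y|},\qquad H(x,y)=\frac1{2\pi}\frac{x_2+y_2}{|x-\bar y|^2}.
\]
The velocity generated by the odd extension of $\zeta$ has first component
\begin{equation}\label{eq:u1}
\int\big(K_1(x-y)+H(x,y)\big)\zeta(y)\,dy.
\end{equation}
Transport by this velocity conserves $M$, $\Pi$ and $E$, and increases $\int x_1\zeta$ at the rate $F$.

\begin{lemma}\label{lem:flux}
If $\|\zeta\|_{L^\infty}$, $M$ and $\Pi$ are at most $\Lambda$, then $E\le C(\Lambda)F^{1/3}$.
\end{lemma}

\begin{proof}
Let $s=4x_2y_2/|x-\bar y|^2\le1$. Then $4\pi G=-\log(1-s)$ and $s\les(x_2+y_2)H$. Hence
\[
G\les s(1+G)\les H^{1/3}(x_2+y_2)^{1/3}(1+G).
\]
Also $G^3\les y_2/|x-y|$, and $\int\zeta(x)|x-y|^{-1}dx\le C(\Lambda)$. The claim follows from H\"older's inequality with three equal exponents.
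\end{proof}

\begin{proposition}[Adding a fast dipole]\label{pr:dip}
Let $\bar u$ be an odd regular solution, let $0\le t_0<t_1\le1$ and $n\in\N$. There are odd regular solutions $u^r$ such that, as $r\to0$:
\begin{enumerate}[\rm(i)]
\item $u^r\to\bar u$ in $C([0,1];L^2)$, and $\|\omega^r\|_{L^p}\le\|\bar\omega\|_{L^p}+C|\log r|^2r^{2/p-1}$ for $1\le p\le2$;
\item $u^r\to\bar u$ uniformly on $[0,t_0]\times B_n$, with all spatial derivatives;
\item the supremum of $|u^r|$ on $[t_0,t_1]\times B_{2/n}$ tends to infinity.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U=1+C(\|\bar\omega\|_{L^1}\|\bar\omega\|_{L^\infty})^{1/2}$, so that the velocity of every rearrangement of $\bar\omega$ is at most $U-1$. Choose $R\ge n$ such that $B_R$ contains the support of $\bar\omega(t_0)$, and set $L=R+2U+10$. Fix a smooth, non-zero $\varphi\ge0$, compactly supported in $B_1\cap\{x_2>0\}$. Put $V=|\log r|^2$.

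Let $u^r$ be the regular solution whose vorticity \emph{at time $t_0$} is $\bar\omega(t_0)$ plus the odd extension of
\[
\zeta(t_0,x)=\frac Vr\,\varphi\Big(\frac{x+Le_1}r\Big).
\]
Transporting the two parts by $u^r$, we write $u^r=u'+u''$, where $u'$ is generated by the transported $\bar\omega(t_0)$ and $u''$ by the odd extension of $\zeta(t)$. The field $u'$ is bounded by $U-1$ and is log-Lipschitz uniformly in $r$. Moreover $M\simeq Vr$ and $\|u''\|_{L^\infty}\les V$. Since $\|u''(t_0)\|_{L^2}\simeq Vr$, (i) follows from~\eqref{eq:rel}.

\smallskip
\textit{Step 1: earlier times}. Use the backward time $s=t_0-t\in[0,t_0]$. Let
\[
\xi(s)=-L+1+Us,\qquad m(s)=\int(x_1-\xi(s))_+^2\,\zeta\,dx,
\]
so that $m(0)=0$. In $dm/ds$, the contributions of $u'$ and $d\xi/ds$ have a non-positive sum. The contribution of $H$ in~\eqref{eq:u1} is non-positive as well. The contribution of $K_1$ is $O(M^2)$ after symmetrization in $x$ and $y$. Hence the mass of $\zeta$ in $\{x_1\ge\xi+1\}$ is $O(M^2)$, and
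\[
|u''|\les M+(M^2V/r)^{1/2}\to0\qquad\text{on }\{x_1\ge\xi+2\}.
\]
For small $r$ no particle of $\zeta$ can thus cross the line $x_1=\xi+3$, and the particles of $\bar\omega(t_0)$ stay in $B_{R+U}$. On $B_{R+U+2}$ the field $u''$ is harmonic and tends to zero. The bootstrap in the proof of Lemma~\ref{lem:comp} then bounds $u'$ in every $C^k$, uniformly in $r$ and $t\le t_0$. Interpolation with (i) gives (ii).

\smallskip
\textit{Step 2: later times}. Consider $[t_0,t_0+\tau]$, where $\tau=C_0L/V$ and $C_0$ is a large absolute constant. Only $u'$ changes $\Pi$ and $E$. It is log-Lipschitz and $u'_2$ vanishes on the axis, so
\[
\Big|\frac{d\Pi}{dt}\Big|\le C_{\bar u}|\log r|(\Pi+rM),\qquad
\Big|\frac{dE}{dt}\Big|\le C_{\bar u}\iint\Big(1+\log_+\frac1{|x-y|}\Big)\zeta(x)\zeta(y)\le C_{\bar u}|\log r|M^2.
\]
Since $\tau|\log r|\to0$, we have $\Pi\les rM$ and $E\gtrsim M^2$ throughout, with absolute constants. Lemma~\ref{lem:flux}, applied to $(r/V)\zeta(t,r\,\cdot)$, gives $F\gtrsim VM$.

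For small $r$ the center of mass of $\zeta$ therefore advances at speed $\gtrsim V$. If $C_0$ is large, it has passed $x_1=L$ at time $t_0+\tau$. All speeds are $O(V)$, so a fixed fraction of the mass is then in $\{x_1>0\}$.

A particle that reaches height $1/n$ has spent a time $\gtrsim1/(nV)$ above height $1/(2n)$. Since $\int\Pi\,dt\les rM\tau$, such particles carry a mass $O(n^2LrM)=o(M)$. Hence some particle crosses the strip $\{-1/n<x_1<0\}$ below height $1/n$ in a time less than $\tau$. As $\tau\to0$, this proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:blow}]
Let $u^0=0$ and $t_n=1-1/n$. Apply Proposition~\ref{pr:dip} to $u^{n-1}$ on $[t_n,t_{n+1}]$, with $r$ so small that the new solution $u^n$ satisfies
\begin{gather*}
\|u^n-u^{n-1}\|_{C([0,1];L^2)}\le2^{-n}\min_{j<n}\exp\Big(-\int_0^1\|\nabla u^j\|_{L^\infty}dt\Big),\\
\|u^n-u^{n-1}\|_{C([0,t_n];C^n(B_n))}\le2^{-n},\qquad \sup_{[t_n,t_{n+1}]\times B_{2/n}}|u^n|\ge n,
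\end{gather*}
and $\|\omega^n\|_{L^p}\le\|\omega^{n-1}\|_{L^p}+2^{-n}$ for $1\le p\le2-1/n$. By Lemma~\ref{lem:comp}, the limit $u$ is a classical solution on $[0,1)$. Its initial vorticity is in $L^p$ for all $p\in[1,2)$, and $|u|\ge n-1$ somewhere in $[t_n,t_{n+1}]\times B_{2/n}$.

If $\tilde u$ is a classical solution with the same datum, Lemma~\ref{lem:ws} and the first inequality above give $\|\tilde u(t)-u^j(t)\|_{L^2}\le2^{-j}$ for all $j$ and $t\le1$. Hence $\tilde u=u$.
\end{proof}

\section{An unstable vortex in an external field}\label{sec:cell}

We identify $\R^2$ with $\mathbb C$ and set
\[
q=\frac1{\sqrt3},\qquad \sigma=\frac{q^3}2,\qquad \lambda=\sigma+\frac i6,\qquad (a_1,a_2)=(1,-q^2),\qquad (q_1,q_2)=(q,1).
\]
For small $h>0$ and $j=1,2$, let $\bar\rho_j$ be a smooth, radial, non-increasing function with integral $\pi q_j^2$. We require it to equal $\mathbf 1_{B_{q_j}}$ at distance at least $h$ from $\partial B_{q_j}$. The vorticity
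\[
\Omega_h=a_1\bar\rho_1+a_2\bar\rho_2
\]
is radial and has zero integral. It is thus steady, and its velocity vanishes outside $B_{1+h}$.

Let $\rho_1(t)$ and $\rho_2(t)$ be smooth rearrangements of $\bar\rho_1$ and $\bar\rho_2$, transported by $K*(a_1\rho_1+a_2\rho_2)+v$, with $v$ divergence-free. We use the coordinate $z=x-c(t)$, where $c(t)$ is the centroid of $\rho_1(t)$. We assume that $g=v_1-iv_2$ is holomorphic in $\{|z|<2\}$, and let $f(t)$ be the supremum of $|g'|$ there.

Put $\tilde\rho_j=\rho_j-\bar\rho_j(z)$. We say that the vortex has \emph{width} $w\ge h$ if each $\tilde\rho_j$ is supported within distance $w$ of the circle $|z|=q_j$. Define
\begin{gather*}
N^2=\int|z|^2(\tilde\rho_1+q^2\tilde\rho_2),\qquad m_j=\int z^2\rho_j,\qquad b=m_1+2i\sigma m_2,\qquad b^-=m_1-2i\sigma m_2,\\
I=\int z\,(a_1\rho_1+a_2\rho_2),\qquad Z=a_1m_1+a_2m_2=\gamma_1b+\bar\gamma_1b^-,
\end{gather*}
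where $\gamma_1=\frac12+\frac{iq^2}{4\sigma}$. Finally, let $\gamma_0=\pi(q^4+2i\sigma)$.

\begin{lemma}\label{lem:cell}
There is an absolute $w_0>0$ such that the following holds, uniformly in $h$, as long as the width is $w\le w_0$. We have $\|\tilde\rho_j\|_{L^1}\les N\les w$, and
\begin{align}
\dot N&\le(\sigma+Cw)N+Cf,\label{eq:N}\\
\big|\dot b-\lambda b-\gamma_0\overline{g'(0)}\big|&\les w(N+f),\label{eq:b}\\
\big|\dot b^-+\bar\lambda b^-\big|&\les wN+f.\label{eq:bm}
\end{align}
Moreover, the width increases at a rate at most $C(N^{1/2}+f)$.
\end{lemma}

\begin{proof}
\textit{Step 1: coercivity}. Let $J_j=\int|z|^2\tilde\rho_j$ and $\phi_j(\theta)=\int\tilde\rho_j(re^{i\theta})\,r\,dr$. Suppose first that $\rho_j$ is the indicator of a set with the area of the disc $B_\ell$, and that $\bar\rho_j=\mathbf 1_{B_\ell}$. On a given ray, let $p_+$ and $p_-$ be the amounts gained and lost, measured in the variable $r^2/2$. Then $\int(r^2-\ell^2)\tilde\rho_j\,r\,dr\ge p_+^2+p_-^2$. Integrating in $\theta$, and then over the level sets of a general $\rho_j$, we get
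\[
\int_0^{2\pi}\phi_j^2\le J_j,\qquad \|\tilde\rho_j\|_{L^1}^2\les J_j.
\]
Also $J_j=\int(|z|^2-q_j^2)\tilde\rho_j\les w^2$. With $\hat\phi_j(k)=\int\phi_je^{ik\theta}d\theta$, Bessel's inequality gives
\begin{equation}\label{eq:bessel}
\sum_{k\ge1}|\hat\phi_j(k)|^2\le\pi J_j.
\end{equation}

\smallskip
\textit{Step 2: motion of the center}. The field $K*\rho_1$ does not move the centroid of $\rho_1$. On the support of $\rho_1$, the field $K*\bar\rho_2$ is a rigid rotation about $c$, while $K*\tilde\rho_2$ and $v$ are harmonic. By the mean value property,
\begin{equation}\label{eq:c}
\begin{split}
\dot c-v|_{z=0}&=a_2(K*\tilde\rho_2)|_{z=0}+O(N^2+fN)\\
&=-\frac{a_2}{2\pi}\Big(\int z\rho_2\Big)^\perp+O(wN+fN).
\end{split}
\end{equation}
The radial velocity of a particle in the moving frame is therefore $O(\sum_j\|K*\tilde\rho_j\|_{L^\infty}+f)$, which is $O(N^{1/2}+f)$. This proves the last assertion of the lemma.

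\smallskip
\textit{Step 3: proof of~\eqref{eq:N}}. We have $\dot J_j=2\int z\cdot\dot z\,\rho_j$, where $\dot z$ is the velocity in the moving frame. The field generated by $\rho_j$ itself contributes nothing, by conservation of angular impulse. The field $v-v|_{z=0}$ contributes $O(fN)$, since a divergence-free field has no flux through circles. The motion of the frame does not affect $J_1$. By~\eqref{eq:c}, it contributes $O(wN^2+fN)$ to $\dot J_2$.

The interaction of the two layers contributes the same quantity $\Gamma$ to $\dot J_1$ and to $q^2\dot J_2$. Only the perturbations enter it:
\[
\Gamma=2a_2\iint z\cdot K(z-\zeta)\,\tilde\rho_1(z)\tilde\rho_2(\zeta)=\frac{q^2}\pi\operatorname{Im}\iint\sum_{k\ge1}\Big(\frac z\zeta\Big)^k\tilde\rho_1(z)\tilde\rho_2(\zeta).
\]
The term $k=1$ vanishes by the choice of $c$. In the remaining sum we replace $z$ and $\zeta$ by their radial projections on the two circles, with an error $O(wN^2)$. By~\eqref{eq:bessel},
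\[
|\Gamma|\le\frac{q^2}\pi\sum_{k\ge2}q^k|\hat\phi_1(k)||\hat\phi_2(k)|+CwN^2\le q^4\sqrt{J_1J_2}+CwN^2\le(\sigma+Cw)N^2.
\]
Thus $\frac d{dt}N^2\le2(\sigma+Cw)N^2+CfN$.

\smallskip
\textit{Step 4: proof of~\eqref{eq:b} and~\eqref{eq:bm}}. In complex notation, $\dot m_j=2\int z\dot z\rho_j$ and $K(z)=i/(2\pi\bar z)$. The terms quadratic in the perturbation are $O(N^2)$. For the interaction of $\tilde\rho_j$ with itself this follows by symmetrization, which produces the bounded kernel $(z-\zeta)/(\bar z-\bar\zeta)$. The motion of the frame contributes $O(N^2+fN)$.

Up to $O(w)$, the steady vortex has angular velocity $\nu_1=(1-q^2)/2$ on the support of $\tilde\rho_1$, and $\nu_2=0$ on the support of $\tilde\rho_2$. The action of $\tilde\rho_l$ on $\bar\rho_j$ is computed from
\[
\int_{B_\ell}\frac z{\bar z-\bar\zeta}\,dz=-\frac\pi2\,\frac{\min(\ell,|\zeta|)^4}{|\zeta|^4}\,\zeta^2,
\]
where $dz$ denotes area. We obtain
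\[
\dot m_j=2i\nu_jm_j-\frac i2\sum_{l=1,2}a_l\frac{\min(q_j,q_l)^4}{q_l^4}\,m_l+\pi q_j^4\,\overline{g'(0)}+O(w(N+f)).
\]
For $q^2=1/3$ the homogeneous part of this system is
\[
\dot m_1=\tfrac i6m_1+2i\sigma^2m_2,\qquad \dot m_2=\tfrac i6m_2-\tfrac i2m_1,
\]
which is diagonalized by $b$ and $b^-$.
\end{proof}

\section{Non-uniqueness (Theorem~\ref{th:non})}\label{sec:non}

\subsection{The steady state}
We fix, in this order, a small $\delta>0$, a small $\eta>0$ such that $Q=\delta/\eta$ is large, a number $\gamma>0$ much smaller than $\eta$, and a large integer $n_0$. The symbol $o(1)$ refers to $n_0\to\infty$ and is uniform in all indices. Let $m$ be the least integer with $(1+\eta)^m\ge20$, and let $k_0=n_0m$.

For $n\ge n_0$ and $k\ge k_0$, define
\[
A_k=(1+\eta)^k,\qquad R_n=\exp(-10^n),\qquad D_n=R_{n+1}^{-\gamma^m}.
\]
The $n$-th \emph{cluster} consists of the indices $nm\le k<(n+1)m$, and $k=nm$ is its \emph{head}. We write $n(k)$ for the cluster of $k$. The radii $r_k$, the distances $d_k$, the ratios $\eps_k=r_k/d_k$ and the centers $c_k\in\R\subset\mathbb C$ are as follows. For the head,
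\[
r_{nm}=\eps_{nm}=R_n,\qquad d_{nm}=1,\qquad c_{nm}=n.
\]
For $k=nm+l$ with $1\le l<m$,
\[
\eps_k=R_{n+1}^{\gamma^{m-l}},\qquad d_k=D_nr_{k-1},\qquad r_k=\eps_kd_k,\qquad c_k=c_{k-1}+d_k.
\]
Thus, within the $n$-th cluster,
\begin{equation}\label{eq:hier}
A_k=D_n^{o(1)},\qquad \eps_k\le D_n^{-1/\gamma},\qquad \eps_{k+1}=\eps_k^{1/\gamma}\ \text{ if $k$ is not the head}.
\end{equation}
With $h_k=D_{n(k)}^{-2}$, we set
\begin{equation}\label{eq:datum}
\omega_0(x)=\sum_{k\ge k_0}(-1)^kA_k\,\Omega_{h_k}\Big(\frac{x-c_k}{r_k}\Big),\qquad u_0=K*\omega_0.
\end{equation}
We call the terms of this sum \emph{cells}. Their velocities have disjoint supports, and the sum is locally finite. Hence $u_0$ is smooth and steady, and $|u_0(x)|\les e^{-|x|^2}$. Since $(1+\eta)^m\le10^{3/2}$,
\[
\|\omega_0\|_{L^p}\les\sum_n10^{3n/2}\exp(-2\cdot10^n/p)\les p^{3/2}.
\]

\subsection{Truncated solutions}
Let $k_1$ be the last index of some cluster. Keep only the cells $k_0,\dots,k_1$, and deform cell $k_1$ about its center by the matrix $\operatorname{diag}(e^\mu,e^{-\mu})$, with $\mu=Q\eps_{k_1+1}^4$. We study the regular solution with this datum for $0\le t\le1$. All the estimates are uniform in $k_1$.

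Each cell consists of two layers transported by the flow. Let $c_k(t)$ be the centroid of the inner layer of cell $k$. We describe the cell using the time $A_kt$ and the coordinate $z=(x-c_k(t))/r_k$ if $k$ is even. If $k$ is odd, we use the complex conjugate of this coordinate, which reverses the sign of the vorticity. Each cell is then in the setting of Section~\ref{sec:cell}, and we denote its quantities by $N_k$, $b_k$, $I_k$, $Z_k$, $w_k$.

Let $f_k$ be the supremum, on the disc of center $c_k(t)$ and radius $D_{n(k)}^{1/2}r_k$, of the gradient of the velocity generated by the other cells. It is measured in the original variables, so that $f\les f_k/A_k$ in Lemma~\ref{lem:cell}.

\smallskip
\textit{Geometry}. Cell $l$ generates a velocity $O(A_lr_l)$. At distance $d$ from its support, the gradient of this velocity is
\begin{equation}\label{eq:crude}
O\big(A_l(r_l/d)^2\big).
\end{equation}
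A continuity argument shows that, for $0\le t\le1$,
\[
c_k(t)-c_{k-1}(t)=d_k(1+o(1)),\qquad c_{nm}(t)=n+o(1),
\]
and that the diameter of cell $k$ grows at a rate $O(A_kr_k)$. Indeed, as long as these bounds hold, cell $l$ is at distance $\gtrsim D_{n(l)}r_l$ from all the others, and $\sum_lA_lD_{n(l)}^{-2}=o(1)$. If $k$ is not a head, the cells $l\ge k-1$ of its cluster generate velocities $O(A_kr_{k-1})=o(d_k)$. All the remaining cells generate a gradient $o(1)$ between $c_{k-1}$ and $c_k$. Finally, all velocities are $o(1)$.

\smallskip
\textit{Impulse}. If $k$ is not a head, let $I_k^*=I_k$ and $f_k^*=f_k$. If $k$ is a head, let $I_k^*$ be the total impulse $\int x\omega$ of its cluster, divided by $A_kr_k^3$. In this case let $f_k^*$ be the largest gradient generated on the cluster by the other clusters. Cells have zero circulation, and internal interactions conserve impulse. Therefore
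\begin{equation}\label{eq:imp}
|\dot I_k^*|\les A_kf_k^*.
\end{equation}

\smallskip
\textit{Far field}. We will define times $0=t_{k_1+1}<t_{k_1}<\dots<t_{k_0}\le1$ such that cell $l$ has width at most $w_0$ up to time $t_l$. Put $M_l=N_l$ for $t\le t_l$, and $M_l=(1+A_l(t-t_l))^2$ afterwards. Expand the Cauchy kernel about $c_l(t)$. At distance $d\gtrsim D_{n(l)}r_l$, cell $l$ generates a gradient
\begin{equation}\label{eq:far}
O\big(A_l|I_l|(r_l/d)^3+A_lM_l(r_l/d)^4\big).
\end{equation}
For $t\le t_l$, this is $O(A_lD_{n(l)}^{-2}N_l)$. More precisely, it is then the sum of a dipole term, of a remainder $O(A_lN_l(r_l/d)^5)$, and of a \emph{quadrupole term} of size $\frac3{2\pi}A_l|Z_l|(r_l/d)^4$.

In the equation~\eqref{eq:b} of cell $l-1$, written in the time $t$, the quadrupole term of cell $l$ produces the forcing
\begin{equation}\label{eq:quad}
\gamma_0\gamma_2A_l\eps_l^4Z_l\,(1+o(1)),
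\end{equation}
where $\gamma_2$ has modulus $3/(2\pi)$ and depends only on the parity of $l$. The forcing involves $Z_l$ and not $\bar Z_l$ because consecutive cells have opposite orientations.

\subsection{The chain reaction}

\begin{proposition}\label{pr:chain}
There are absolute constants $c_*,C_*>0$ and times $t_k$ as above such that, for $k_0\le k\le k_1$, the following holds at time $t_{k+1}$:
\begin{equation}\label{eq:H}
|b_k|\ge c_*Q\eps_{k+1}^4,\qquad \max_{j\le k}N_j\le C_*Q\eps_{k+1}^4,\qquad |I_{k+1}^*|\le\eps_{k+1}^2.
\end{equation}
The last condition is void for $k=k_1$. Moreover $|Z_k(t_k)|\gtrsim\delta$.
\end{proposition}

\begin{proof}
For $k=k_1$, \eqref{eq:H} holds by the choice of the deformation. We argue by downward induction on $k$. Assume~\eqref{eq:H}, and set
\[
n=n(k),\quad D=D_n,\quad \kappa=\eps_{k+1}^4,\quad s=A_k(t-t_{k+1}),\quad \beta=b_k(t_{k+1}),\quad a(t)=|\beta|e^{\sigma s}.
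\]
Define $t_k$ by $a(t_k)=\delta$, and call $[t_{k+1},t_k]$ \emph{stage $k$}. Then
\begin{equation}\label{eq:len}
\sigma A_k(t_k-t_{k+1})\le\log(1/\kappa).
\end{equation}
The stages of the $n$-th cluster last $O(10^n/20^n)$ altogether, so all the times are less than $1$.

During stage $k$, we call the cells $j<k$ \emph{waiting} and the cells $l>k$ \emph{spent}. Let $\mathcal N(t)$ and $\mathcal W(t)$ be the suprema over $[t_{k+1},t]$ of $\max_{j\le k}N_j$ and of $\max_{j<k}N_j$, respectively. We write $X\lss Y$, or $X=O_*(Y)$, if $X\le D^CY$ for an absolute constant $C$. By~\eqref{eq:hier} and the choice of $\gamma$, such factors are negligible compared with $\eps_l^{-\eta/10}$ for $nm\le l\le(n+1)m$.

We work under the continuity assumptions that $w_k\le w_0$, and that $w_j\le D_{n(j)}^{-1}$ as long as cell $j$ is waiting. They are improved in Steps~2 and~6. The second one implies $A_jw_j=o(1)$.

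\smallskip
\textit{Step 1: the spent cells}. Suppose first that $k+1$ is not a head. By~\eqref{eq:crude}, the cells $l\ge k+2$ generate a gradient $O_*(\eps_{k+2}^2)=o(\kappa)$ on all the cells $j\le k+1$. To cell $k+1$ we apply~\eqref{eq:far}.

If $k+1$ is a head, we expand instead the field of its whole cluster about $c_{k+1}(t)$. The other cells of that cluster have negligible second moments, of order $A_kr_{k+2}^2d_{k+2}^2=o(R_{n+1}^4)$. The later clusters generate a gradient $O_*(R_{n+2}^2)=o(\kappa)$.

In both cases $f_{k+1}^*\les\mathcal N+\kappa$, so that $|I_{k+1}^*|\lss\eps_{k+1}^2+\mathcal N$ by~\eqref{eq:imp} and~\eqref{eq:H}. Hence, on the cells $j\le k$, the spent cells generate a gradient
\begin{equation}\label{eq:spent}
O\big(A_k\kappa(1+s)^2\big)+O_*\big(\eps_{k+1}^3\mathcal N\big).
\end{equation}
Adding the mutual interactions of the cells $j\le k$, we get
\begin{equation}\label{eq:f}
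f_j\les A_k\kappa(1+s)^2+o(1)\,\mathcal N\qquad\text{for }j\le k.
\end{equation}

\smallskip
\textit{Step 2: growth of cell $k$}. As long as $\mathcal N\le4(C_*/c_*)a$, Lemma~\ref{lem:cell} gives $w_k\les D^{-1}+a^{1/2}$. Thus $w_k\le w_0/2$ and $\int w_k\,ds\les\delta^{1/2}+o(1)$. Recall that $\kappa\le|\beta|/(c_*Q)$ and that the stage has length less than $1$. Then~\eqref{eq:N}, \eqref{eq:f} and Gr\"onwall's inequality improve the bound to $\mathcal N\le3(C_*/c_*)a$, provided $\delta$ is small and $Q$ is large. So the bound holds throughout the stage.

Integrating~\eqref{eq:b} and~\eqref{eq:bm}, we find
\begin{equation}\label{eq:Z}
Z_k=\gamma_1\beta e^{\lambda s}+O\big((\delta^{1/2}+Q^{-1})\,a\big)+O(Q\kappa).
\end{equation}
In particular $|Z_k(t_k)|\gtrsim\delta$. If $k=k_0$, there is nothing more to prove.

\smallskip
\textit{Step 3: the waiting cells}. Put $\kappa'=\kappa$ if $k$ is not a head, and $\kappa'=\eps_k^4\kappa$ if it is. In Steps~4 and~5 we verify the following three facts.
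\begin{enumerate}[(a)]
\item At time $t_{k+1}$ we have $\mathcal W+|I_k^*|\lss\kappa'$.
\item During the stage, $f_k^*\lss\kappa'+\mathcal W+\eps_k^4a$.
\item On the waiting cells, the gradient generated by the cells $l\ge k$ is the quadrupole term of cell $k$, up to an error $O_*(\kappa'+\eps_k^3|I_k^*|)+o(\eps_k^4a)$.
\end{enumerate}
By (a), (b) and~\eqref{eq:imp},
\begin{equation}\label{eq:Ik}
|I_k^*|\lss\kappa'+\mathcal W+\eps_k^4a.
\end{equation}
So the error in (c) is $O_*(\kappa')+o(1)(\mathcal W+\eps_k^4a)$. By~\eqref{eq:N} and~\eqref{eq:Z},
\[
\dot{\mathcal W}\le(\sigma A_{k-1}+o(1))\mathcal W+C_0A_k\eps_k^4a+O_*(\kappa').
\]
Here and below $C_0$ denotes absolute constants that do not depend on $c_*$ and $C_*$. Since $A_{k-1}=A_k/(1+\eta)$, we obtain
\begin{equation}\label{eq:W}
\mathcal W\le C_0\eta^{-1}\eps_k^4a+O_*\big(\kappa'e^{\sigma s/(1+\eta)}\big).
\end{equation}
By~\eqref{eq:len} and~\eqref{eq:hier}, the last term is $o(\eps_k^4)$ throughout the stage, in both cases. Thus $\mathcal W(t_k)\le2C_0Q\eps_k^4$, and $|I_k^*(t_k)|\lss\eps_k^4$.

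Now integrate~\eqref{eq:b} for cell $k-1$, using~\eqref{eq:quad}, \eqref{eq:Z} and (c). The errors that grow at most like $e^{\sigma s/(1+\eta)}$ contribute $o(\eps_k^4)$, as in~\eqref{eq:W}. With $s_k=A_k(t_k-t_{k+1})$, we get
\[
b_{k-1}(t_k)=\gamma_0\gamma_1\gamma_2\,\eps_k^4\,\beta e^{\lambda s_k}\,\frac{1+\eta}{\lambda\eta}\Big(1+O(\delta^{1/2}+Q^{-1})+o(1)\Big).
\]
Since $|\beta|e^{\sigma s_k}=\delta$, this has modulus at least $Q\eps_k^4/C_0$. We fix $c_*$ and $C_*$ in terms of $C_0$ and of the initial deformation, before choosing $\delta$ and $Q$. Then~\eqref{eq:H} holds with $k-1$ in place of $k$.

\smallskip
\textit{Step 4: proof of \textup{(a)--(c)} when $k$ is not a head}. Since $|I_k|\les N_k$, (a) follows from~\eqref{eq:H}. By Step~2 and~\eqref{eq:hier}, the quantity in~\eqref{eq:spent} is $O_*(\kappa+\eps_k^5a)$. This gives (b). Together with the expansion of the field of cell $k$, it gives (c).

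\smallskip
\textit{Step 5: proof of \textup{(a)--(c)} when $k=nm$ is the head}. Write $R=R_n$. The other cells $l$ of the cluster lie within distance $O(DR)$ of the head, and $r_l\le\eps_lDR$. Move their dipole terms to $c_k(t)$, where they combine with that of the head into the total impulse. On the clusters $n'<n$, the $n$-th cluster then generates the quadrupole term of its head, up to an error
\begin{equation}\label{eq:cl}
O_*\Big(R^3|I_k^*|+R^5N_k+R^4\sum_{l}e_l\Big),\qquad e_l=\eps_l^3|I_l|+\eps_l^4M_l.
\end{equation}
The sum is over $nm<l<(n+1)m$. The later clusters add $O_*(R_{n+1}^2)=O_*(R^{20})$.

During stage $k$, Step~1 gives $e_{k+1}\lss\kappa+\eps_{k+1}^3a$. For $l\ge k+2$ we have $e_l\lss\eps_l^3\le\kappa$. This proves (c). Assertion (b) holds because $f_k^*\les\mathcal W+O_*(R^{20})$.

For (a) we go back to time $t_{(n+1)m}$ and follow the earlier stages of the cluster. During such a stage $j$, where $nm<j<(n+1)m$, let $a_j(t)$ be the corresponding function $a(t)$, and define
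\[
\mathcal G(t)=\eps_{j+1}^4e^{\sigma A_{j-1}(t-t_{j+1})}+\eps_j^4a_j(t).
\]
Steps~1--4, applied to stage $j$, show that $N_k+\sum_le_l\lss\mathcal G$. Indeed, \eqref{eq:W} controls the waiting cells and~\eqref{eq:Ik} controls the impulse of cell $j$. The spent cells are treated as in the previous paragraph.

The function $\mathcal G(t)e^{-\sigma A_{k-1}t}$ increases during each of these stages. It also increases from one stage to the next, since $\mathcal G$ ends stage $j$ at $(\delta+o(1))\eps_j^4$.

Let $\mathcal O(t)$ be the supremum of $\max_{j<k}N_j$ over $[t_{(n+1)m},t]$. At time $t_{(n+1)m}$, \eqref{eq:H} gives $\mathcal O+|I_k^*|\lss R^{40}$. By~\eqref{eq:N}, \eqref{eq:imp} and~\eqref{eq:cl},
\[
\dot{\mathcal O}\le(\sigma A_{k-1}+1)\,\mathcal O+O_*\big(R^4\mathcal G+R^3|I_k^*|+R^{20}\big),\qquad |\dot I_k^*|\lss\mathcal O+R^{20}.
\]
By~\eqref{eq:len},
\[
\sigma A_{k-1}(t_{k+1}-t_{(n+1)m})\le4\big((1+\eta)^{-m}+2\gamma\big)\log(1/R_{n+1})\le5\log(1/R).
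\]
Gr\"onwall's inequality and the monotonicity above yield, at time $t_{k+1}$,
\[
\mathcal O+|I_k^*|\lss R^4\eps_{k+1}^4+R^{15}\les\kappa'.
\]
This is (a).

\smallskip
\textit{Step 6: the widths}. By Step~3, a waiting cell $j$ has $N_j+f_j\lss\eps_k^4$ during stage $k$. Its width thus grows at a rate $O_*(\eps_k^2)$, which is at most $D_{n(j)}^{-2}$. The total time is less than $1$ and the initial width is $O(D_{n(j)}^{-2})$. This improves the assumption on $w_j$ and closes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:non}]
The truncated solutions have uniformly bounded energy, and their vorticities are uniformly bounded in $L^3$. Their velocities are thus uniformly bounded for all times. On each bounded set their data coincide with $u_0$, up to an error tending to zero in every $C^k$ as $k_1\to\infty$. By Lemma~\ref{lem:comp}, a subsequence converges to a bounded classical solution $u$ on $[0,\infty)$ with datum $u_0$. Being bounded and smooth, $u$ has a global flow of smooth area-preserving diffeomorphisms, which transports the vorticity. It conserves energy by Lemma~\ref{lem:ws}.

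For $t\le1$, cell $k_0$ is the only vorticity of the truncated solutions in the fixed disc of center $n_0$ and radius $d_{k_0+1}/2$, and it stays well inside this disc. Suppose that $u(t)=u_0$ for all $t\le1$. Then these vorticities converge uniformly to a radial function with zero integral. Hence $Z_{k_0}\to0$ uniformly on $[0,1]$. This contradicts the bound $|Z_{k_0}(t_{k_0})|\gtrsim\delta$, so $u$ is not steady.

Since $u_0$ is steady, $\partial_tu(0)=0$. The fields $u((t-\tau)_+,\cdot)$, for $\tau\ge0$, are therefore classical solutions. They are distinct, because they leave $u_0$ at different times.
\end{proof}

\appendix
\section{Two lemmas on classical solutions}\label{app}

\begin{lemma}[Compactness]\label{lem:comp}
Let $u^n$ be regular solutions with uniformly bounded energy.
\begin{enumerate}[\rm(i)]
\item If $u^n\to u$ locally uniformly on $J\times\R^2$, with all spatial derivatives, then $u$ is a classical solution on $J$.
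\item Suppose that $u^n(0)$ is bounded in $C^k_{\rm loc}$ for every $k$. Suppose also that, for each $T$, the displacements of the particles during $[0,T]$ are bounded uniformly in $n$. Then a subsequence converges as in \textup{(i)}, with $J=[0,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\nabla P^n=\nabla(-\Delta)^{-1}\dive\dive(u^n\otimes u^n)$. On $B_{R/4}$, the part of $u^n\otimes u^n$ lying outside $B_{R/2}$ contributes $O(R^{-3})$ to $\nabla P^n$ and to each of its derivatives, by the energy bound. The remaining part is controlled by local norms of $u^n$. Hence local bounds on the spatial derivatives of $u^n$, or their convergence, imply the same for $\partial_tu^n$. This proves (i).

In (ii), fix $T$. The backward trajectories issuing from a given ball stay in a larger ball, independent of $n$. So the vorticities are locally bounded, uniformly in $n$. Interior elliptic estimates and the energy bound show that the velocities are locally log-Lipschitz. The inverse flows, and hence the vorticities, are then locally H\"older continuous. By Schauder's estimates the velocities are locally Lipschitz, and so are the inverse flows and the vorticities. Thus the velocities are bounded in $C^{1,1/2}_{\rm loc}$.

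A bound on the velocities in $C^{k,1/2}_{\rm loc}$ gives the same bound on the inverse flows and on the vorticities. It therefore gives a bound on the velocities in $C^{k+1,1/2}_{\rm loc}$. We conclude by induction and the Arzel\`a--Ascoli theorem.
\end{proof}

\begin{lemma}[Weak--strong stability]\label{lem:ws}
Let $\tilde u$ be a classical solution whose initial vorticity is in $L^{6/5}$. Then $\tilde u$ conserves energy. For every regular solution $u$ and all times $t,t'$,
\begin{equation}\label{eq:rel}
\|\tilde u(t)-u(t)\|_{L^2}\le\|\tilde u(t')-u(t')\|_{L^2}\exp\Big|\int_{t'}^t\|\nabla u\|_{L^\infty}\,ds\Big|.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi\in C^1(\R)$ be bounded, with $0\le\Phi(s)\le|s|^{6/5}$, and let $y(t)=\int\Phi(\tilde\omega)\chi(x/R)^2dx$. The vorticity equation gives $|\dot y|\le C_\Phi R^{-1}\|\tilde u\|_{L^2}\sqrt y$. Letting $R\to\infty$ and then $\Phi\uparrow|s|^{6/5}$, we obtain $\|\tilde\omega(t)\|_{L^{6/5}}\le\|\tilde\omega(0)\|_{L^{6/5}}$. By Sobolev's inequality, $\tilde u$ is bounded in $L^3$.

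The difference between the pressure gradient and $\nabla(-\Delta)^{-1}\dive\dive(\tilde u\otimes\tilde u)$ is harmonic. After integration against a test function of time, it lies in $H^{-3}(\R^2)$, so it vanishes. The pressure can thus be taken in $L^{3/2}$, and the energy flux is integrable. We may then remove the cut-off in the local energy identities for $\tilde u$ and for $\tilde u-u$. The first gives conservation of energy. The second gives
\[
\frac d{dt}\|\tilde u-u\|_{L^2}^2=-2\int\big((\tilde u-u)\cdot\nabla u\big)\cdot(\tilde u-u),
\]
and~\eqref{eq:rel} follows.
\end{proof}

\end{document}
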